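# The critical noise level for computing Nash equilibria of Gaussian perturbed games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing a Nash equilibrium of a two-player game is PPAD-hard in the worst case, but easy with high probability when the payoffs are pure Gaussian noise. Smoothed analysis connects these cases by adding noise of standard deviation $\sigma$ to an arbitrary $n\times n$ game with payoffs in $[-1,1]$. This paper locates the value of $\sigma$ at which PPAD-hardness ends, up to a factor of order $\log\log n$. For $\sigma\ge\sqrt{\log\log n}$, the perturbed game has with high probability an exact equilibrium supported on at most $(\log n)^2$ strategies, so one can be found in quasi-polynomial time. For $\sigma\le 1/(120\sqrt{\log\log n})$, the problem is PPAD-hard under randomized reductions. Both proofs work with one cell of the normal map of the game at a time.

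## 1 Introduction

We study how much Gaussian noise must be added to a two-player game before its equilibria stop being hard to compute. Let $\bar A$ and $\bar B$ be arbitrary $n\times n$ matrices with entries in $[-1,1]$, which we call the *means*. Let $G$ and $G'$ be independent matrices with independent standard normal entries, and let $\sigma=\sigma(n)>0$. The perturbed game has payoff matrices
$$A=\bar A+\sigma G,\qquad B=\bar B+\sigma G'. \tag{1}$$
An equilibrium is a pair of probability vectors $(x,y)$ with $x^TAy=\max_i(Ay)_i$ and $x^TBy=\max_j(B^Tx)_j$. We write $\mathrm{SN}(\sigma)$ for the problem of finding one. Its formal definition is in §2.

Without noise, the problem is PPAD-complete by the work of Daskalakis, Goldberg and Papadimitriou [7] and of Chen, Deng and Teng [5]. With zero means it is easy. Bárány, Vempala and Vetta [3] showed that there is then, with high probability, an equilibrium with supports of size two; see Collevecchio, Lugosi, Vetta and Zhang [6] for Bernoulli payoffs. Spielman and Teng [13] conjectured that the problem has polynomial smoothed complexity. However, it remains PPAD-hard when $\sigma$ is an inverse polynomial in $n$ [5]. Boodaghians, Brakensiek, Hopkins and Rubinstein [4] later proved hardness for all noise supported on $[-\varepsilon,\varepsilon]$, where $\varepsilon$ is a small universal constant.

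These results leave open where the hardness ends. The theorem of [4] applies to Gaussian noise by truncation, which requires $\sigma=O(1/\sqrt{\log n})$. Above that level the largest noise entries exceed the means. The theorem of [3] transfers to arbitrary means by a total variation bound when $\sigma/n\to\infty$. To our knowledge, no subexponential algorithm was known for arbitrary means at any polylogarithmic $\sigma$.

This paper proves that

- $\mathrm{SN}(\sigma)$ can be solved in time $n^{O(\log^2 n)}$ if $\sigma\ge\sqrt{\log\log n}$ (Theorem 5);
- $\mathrm{SN}(\sigma)$ is PPAD-hard if $\sigma\le 1/(120\sqrt{\log\log n})$ (Theorem 6).

Thus, unless PPAD has randomized quasi-polynomial algorithms, the critical exponent in the family $\sigma=(\log n)^{\alpha}$ is $\alpha=0$. We do not decide the window between the two bounds, which contains constant $\sigma$. Nor do we decide whether the running time can be made polynomial.

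Our approach resembles the conditioning method that Lamm, Lu and Budhiraja [8] developed for confidence intervals in stochastic variational inequalities. To handle a Gaussian vector transformed by a piecewise linear normal map, they condition on the cone containing the solution. The map is linear on that cone, so the calculation becomes Gaussian, and the results are then summed over the cones. Our sums run over pairs of supports, which index the cells of the normal map of a game. That map need not be injective and its dimension grows, so the estimates must be developed afresh.

For large noise, we use cells in which each player puts a large weight on one fixed strategy, called the *hub*, and small weights on about $\log^2 n/\log\log n$ others. The Gaussian entries of the hubs select the few strategies that can be best responses. Among those strategies the means matter little, once their average effect has been absorbed by a fixed point argument. We then show that conditioning on a solution in one cell has little effect, on average, on the other cells.

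For small noise, we follow [4] in superimposing a random zero-sum game on a blown-up hard game and showing that every equilibrium is spread out. Here the noise dominates the means at leading order, so estimates that lose constant factors are of no use. We compare the probability cost of each sub-block of a cell with the number of such sub-blocks, and integrate over a nested family of them. The leading terms cancel, and what remains is a penalty from the zero-sum part.

Throughout, $L=\log n$ and $n$ is sufficiently large. The letter $C$ denotes absolute constants, and $o(1)$ terms are uniform in the means. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\varphi$ and $\bar\Phi$ for the standard normal density and upper tail.

Section 2 gives the normal map formulation and the results we quote. Section 3 proves two theorems on the supports of equilibria, and §4 derives their computational consequences. Two examples are given in §5.

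## 2 Background

Let $S$ be the product of the two probability simplices and let $F(x,y)=-(Ay,B^Tx)$. The equilibria are the solutions of the variational inequality $0\in F(x,y)+N_S(x,y)$, where $N_S$ is the normal cone. Equivalently, they are the projections $\Pi_S(z)$ of the zeros of the normal map $F(\Pi_S(z))+z-\Pi_S(z)$ of Robinson [11].

The normal map is affine on each cell of a polyhedral subdivision, with one cell for each pair $(I,J)$ of nonempty sets of rows and columns. That cell contains a zero exactly when there are probability vectors $x,y$, supported in $I,J$ respectively, and numbers $v,v'$ such that
$$(Ay)_i\le v\ \text{ with equality for } i\in I,\qquad (B^Tx)_j\le v'\ \text{ with equality for } j\in J. \tag{2}$$
For a fixed game, (2) is a linear feasibility problem. For fixed $x,y,v,v'$, it is a system of linear conditions on Gaussian variables. It is also homogeneous, so the normalization of $x$ and $y$ can be postponed.

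A *reading* of a game with noise level $\sigma$ is any game whose entries differ from it by at most $\sigma/n$. The input of $\mathrm{SN}(\sigma)$ is $(A/\sigma,B/\sigma)$ truncated to $n$ binary places, which is a rescaled reading. An algorithm *solves* $\mathrm{SN}(\sigma)$ if, for all large $n$ and all means, it returns an exact equilibrium of its input with probability at least $1/2$. We consider two ranges of noise.

**Assumption 1.** $\sigma\ge\sqrt{\log L}$.

**Assumption 2.** $\sigma\le 1/(120\sqrt{\log L})$.

The following two theorems are from [5] and [12] respectively.

**Theorem 1.** *The following problem is PPAD-complete: given $P,P'\in[0,1]^{b\times b}$, find mixed strategies from which neither player can gain more than $1/b$ by deviating.*

**Theorem 2.** *Let $M$ be a fixed $k\times k$ matrix, and let $G_k$ have independent standard normal entries. For $s,r>0$,*
$$\Pr(\|(M+sG_k)^{-1}\|\ge r)\le 2.35\sqrt k/(sr).$$

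We use the Mills ratio bounds
$$z\,\bar\Phi(z)\le\varphi(z)\le(1+|z|)\,\bar\Phi(z). \tag{3}$$
Finally, let $U,\tilde U$ be jointly normal standard variables with correlation $\varrho\in[0,1)$ and joint density $\varphi_\varrho$. Put $\Theta=(z^2+\tilde z^2)/(2(1+\varrho))$. Then
$$\varphi_\varrho(z,\tilde z)\le\frac{e^{-\Theta}}{2\pi\sqrt{1-\varrho^2}},\qquad\text{and for } z,\tilde z\ge0,\quad \Pr(U>z,\ \tilde U>\tilde z)\le e^{-\Theta}. \tag{4}$$
Both bounds hold because the covariance matrix has largest eigenvalue $1+\varrho$. The second also uses $\Pr(\chi_2^2\ge2\Theta)=e^{-\Theta}$.

## 3 Supports of equilibria in perturbed games

This section proves two structural results. Theorem 3 produces an equilibrium with small supports for all means when the noise is large. Theorem 4 gives means for which every equilibrium is spread out when the noise is small. The notation of each subsection is local to it.

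### 3.1 Large noise (an equilibrium with small supports)

Suppose Assumption 1 holds. Divide the payoffs by $\sigma$, so that $A=G+\epsilon\bar A$ and $B=G'+\epsilon\bar B$ with $\epsilon=1/\sigma$. Number the strategies $0,\dots,n-1$, with $0$ as the hub, and set
$$t=6\sqrt{\log L},\qquad k=\lceil L^2/t^2\rceil,\qquad h=\frac{t}{\sqrt{kL}},\qquad \tau=L^{-7}.$$
Note that $\epsilon t\le6$, $kh^2=t^2/L$ and $kh=(1+o(1))\sqrt L$.

Let $p,q$ be probability vectors on $\{1,\dots,n-1\}$. A random *candidate* $\gamma=(x,y)$ is given by
$$x=e_0+\sum_{l=1}^k x^{(l)}e_{i_l},\qquad y=e_0+\sum_{l=1}^k y^{(l)}e_{j_l},$$
where $i_l\sim p$, $j_l\sim q$, the weights $x^{(l)},y^{(l)}$ are uniform on $[h,2h]$, and all choices are independent. Write $I=\{i_1,\dots,i_k\}$ and $J=\{j_1,\dots,j_k\}$. Given a number $v$, put
$$z_i(y)=\frac{v-\epsilon(\bar Ay)_i}{\|y\|}.$$
The first lemma chooses $p$ and $q$ as a variant of a quantal response equilibrium [10].

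**Lemma 1.** *There are positive $p,q$, numbers $v,v'=(1+o(1))\sqrt{2L}$, and a set of candidates of probability at least $1/2$, called regular, with the following properties. For a regular candidate, $|I|=|J|=k$ and $z_i(y)=(1+o(1))\sqrt{2L}$ for all $i\ge1$. Moreover, there are $g_i\ge0$ such that*
$$\sum_{i\ge1}\bar\Phi(z_i(y))\le Ck,\qquad \bar\Phi(z_i(y))\ge kp_ie^{-g_i},\qquad \sum_{i\in I}e^{3g_i}\le Ck. \tag{5}$$
*The same holds with $(\bar B^T,x,v',q,J)$ in place of $(\bar A,y,v,p,I)$.*

*Proof.* Let $\nu^2=1+\frac73kh^2$. For any $q$, put $\mu_i=\epsilon E(\bar Ay)_i$, and define $v$ and $p$ by
$$\sum_{i\ge1}\bar\Phi\Big(\frac{v-\mu_i}{\nu}\Big)=k,\qquad p_i=\frac1k\,\bar\Phi\Big(\frac{v-\mu_i}{\nu}\Big).$$
Then $p$ is a continuous function of $q$. The same construction with $\bar B^T$ gives $v'$ and $q$ as continuous functions of $p$. By Brouwer's theorem we may choose a fixed point $(p,q)$.

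Every candidate satisfies $|\epsilon(\bar Ay)_i|\le\epsilon(1+2kh)=o(\sqrt L)$. Hence $v=(1+o(1))\sqrt{2L}$ and $p_i=n^{-1+o(1)}$, and likewise for $v'$ and $q$. Repeated indices therefore have probability $o(1)$. The variance of $\sum_l(y^{(l)})^2$ is at most $16kh^4=o(L^{-2})$. So with probability $1-o(1)$ the indices are distinct and $|\|y\|^2-\nu^2|\le1/L$.

Put $\Delta_i=\epsilon(\bar Ay)_i-\mu_i$ and $g_i=2+2\sqrt L|\Delta_i|$. On the event just described, $z_i(y)$ and $(v-\mu_i)/\nu$ are both $(1+o(1))\sqrt{2L}$, and they differ by at most $L^{-1/2}+|\Delta_i|$. By (3), the slope of $\log\bar\Phi$ between them is at most $2\sqrt L$ in absolute value. Thus
$$e^{-g_i}\le\frac{\bar\Phi(z_i(y))}{kp_i}\le e^{g_i}.$$
Hoeffding's lemma gives $Ee^{\theta\Delta_i}\le\exp(2\theta^2\epsilon^2t^2/L)$ for every real $\theta$, so $Ee^{3g_i}\le C$. Since $I$ is independent of $y$, both $\sum_i kp_ie^{g_i}$ and $\sum_{i\in I}e^{3g_i}$ have mean at most $Ck$. Apply Markov's inequality, with failure probability $1/10$, to these two sums and to their two analogues for $x$. ∎

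We now condition on $A_{00}$ and $B_{00}$, and suppose that both are at most $\sqrt L$ in absolute value. For a regular candidate, let $\mathcal E_A(\gamma)$ be the following thickened form of the first half of (2):
$$|(Ay)_i-v|\le\tau\ \text{ for } i\in I\cup\{0\},\qquad (Ay)_i\le v-1/L\ \text{ for all other } i.$$
Define $\mathcal E_B(\gamma)$ in the same way, and let $\mathcal E(\gamma)$ be the intersection of these two independent events. The effect of conditioning on one candidate is measured by
$$R_A(\gamma,\tilde\gamma)=\frac{\Pr(\mathcal E_A(\tilde\gamma)\mid\mathcal E_A(\gamma))}{\Pr(\mathcal E_A(\tilde\gamma))}$$
and by its analogue $R_B$.

**Lemma 2.** *Let $\gamma,\tilde\gamma$ be regular, and put $a'=|J\cap\tilde J|$ and $D=\|y-\tilde y\|$. Then*
$$R_A\le e^{Ck}\prod_{i\in I\cap\tilde I}\frac1{kp_i\sqrt L\max(D,\tau)}. \tag{6}$$
*If $a'\le k/10$, then also*
$$R_A\le(1+o(1))\,e^{Ca'}\prod_{i\in I\cap\tilde I}\frac{C}{L^5kp_i}. \tag{7}$$

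*Proof.* The rows of $A$ are independent. Hence $R_A=\prod_iR_i$, where $R_i$ is the probability that row $i$ meets both of its conditions, divided by the product of the two separate probabilities.

For $i\ge1$, the variables $(Gy)_i/\|y\|$ and $(G\tilde y)_i/\|\tilde y\|$ are standard normal with a correlation $\varrho\ge0$. Since $y_0=\tilde y_0=1$, Lagrange's identity gives $\|y\|^2\|\tilde y\|^2-\langle y,\tilde y\rangle^2\ge D^2$. Thus $1-\varrho^2\ge D^2/2$ and $1/(1+\varrho)\ge1/2+D^2/16$. Write $z_i=z_i(y)$ and $\tilde z_i=z_i(\tilde y)$. Since $z_i^2+\tilde z_i^2\ge3L$, the quantity in (4) satisfies
$$e^{-\Theta}\le C\theta\sqrt{\varphi(z_i)\varphi(\tilde z_i)},\qquad\text{where }\theta=e^{-3LD^2/32}. \tag{8}$$
If $a'\le k/10$, then $LD^2\ge2L(k-a')h^2\ge1.8t^2$, and so $\theta\le L^{-6}$. Shifting $z_i$ or $\tilde z_i$ by at most $1/L$ changes the densities and tails below by factors $1+o(1)$. We treat four kinds of rows.

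*Rows outside $I\cup\tilde I\cup\{0\}$.* Let $\pi_i,\tilde\pi_i$ be the probabilities of violating the two conditions, and let $\pi_i^*$ be the probability of violating both. We have $\pi_i\le2\bar\Phi(z_i)\le n^{-1/2}$, and likewise for $\tilde\pi_i$, so $R_i\le1+2\pi_i^*$. By (5), $\sum\pi_i^*\le Ck$. If $a'\le k/10$, then (3), (4), (8) and the Cauchy–Schwarz inequality improve this to $\sum\pi_i^*\le Ck\sqrt L\,L^{-6}=o(1)$.

*Rows in exactly one of $I,\tilde I$.* Each has $R_i\le(1-n^{-1/2})^{-1}$. Their product is at most $1+o(1)$.

*Rows in $I\cap\tilde I$.* The separate probabilities are of order $\tau\varphi(z_i)$ and $\tau\varphi(\tilde z_i)$. The joint probability is at most their geometric mean. By (4) and (8), it is also at most $C\tau^2\theta D^{-1}\sqrt{\varphi(z_i)\varphi(\tilde z_i)}$. By (3) and (5), $\varphi(z_i)\ge\sqrt L\,kp_ie^{-g_i}$. Therefore
$$R_i\le\frac{Ce^{(g_i+\tilde g_i)/2}}{kp_i\sqrt L}\min\Big(\frac\theta D,\frac1\tau\Big).$$
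The last inequality in (5) gives $\sum_{i\in I}g_i\le Ck$, and $e^{g_i}\le L$ for $i\in I$. These bounds yield the products in (6) and (7) respectively.

*The hub row.* As $A_{00}$ is fixed, the random parts are $\sum_{j\in J}G_{0j}y_j$ and $\sum_{j\in\tilde J}G_{0j}\tilde y_j$. Their standard deviations lie in $[t/\sqrt L,1]$. Each must fall in an interval of length $2\tau$ contained in $[-3\sqrt L,3\sqrt L]$, so its standardized value is at most $3\sqrt k$ in absolute value. Each probability is therefore at least $2\tau\varphi(3\sqrt k)$, and $R_0\le e^{Ck}$.

The correlation of the two sums is some $\varrho_0\in[0,4a'/k]$. If $a'\le k/10$, then (4) bounds the ratio of the joint density to the product density by $(1-\varrho_0^2)^{-1/2}e^{9k\varrho_0}\le e^{Ca'}$.

Multiplying the four contributions proves the lemma. ∎

We now sum over cells by a weighted second moment argument, in the spirit of [1]. Let $E_\gamma$ denote averaging over a candidate conditioned to be regular, and define the following function of the game:
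$$X=E_\gamma\left[\frac{\mathbf 1_{\mathcal E(\gamma)}}{\Pr(\mathcal E(\gamma))}\right].$$

**Proposition 1.** *$X\to1$ in probability.*

*Proof.* We have $EX=1$ and $EX^2=E_\gamma E_{\tilde\gamma}[R_AR_B]$, so it suffices to bound the latter by $1+o(1)$. Fix $\gamma$, and let $a=|I\cap\tilde I|$ and $a'=|J\cap\tilde J|$. By (7), pairs with $a=a'=0$ contribute at most $1+o(1)$.

For the other pairs we first apply Lemma 2. We then replace the law of $\tilde\gamma$ by twice the unconditioned law, restricted to distinct indices. Under the unconditioned law, for $I'\subset I$ and $J'\subset J$,
$$\Pr(I'\subset\tilde I,\ J'\subset\tilde J)\le\prod_{i\in I'}kp_i\prod_{j\in J'}kq_j. \tag{9}$$
By (7) and (9), pairs with $1\le\max(a,a')\le k/10$ contribute at most
$$C\big((1+CL^{-5})^{2k}-1\big)=o(1).$$

Suppose that $\max(a,a')>k/10$, and condition on the indices of $\tilde\gamma$. The weights of $\tilde y$ are uniform on a $k$-dimensional cube of side $h$. A ball of radius $rh\sqrt k$ has volume at most $(5rh)^k$. Hence $V=\sqrt LD/t$ satisfies $\Pr(V\le r)\le(5r)^k$. Since $a\le k$ and $\sqrt L\ge t$,
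$$E\big[(\sqrt L\max(D,\tau))^{-a}\big]\le t^{-a}\Big(1+\int_\tau^1ar^{-a-1}(5r)^k\,dr\Big)\le e^{Ck}t^{-a}.$$
The weights of $\tilde x$ are independent of those of $\tilde y$ and give the same bound with $a'$. There are at most $4^k$ choices for the two intersections. By (6) and (9), these pairs contribute at most $e^{Ck}t^{-k/10}$, which tends to zero because $t\to\infty$. ∎

It remains to turn a thickened solution into an exact one.

**Theorem 3.** *Under Assumption 1, for any means, with probability $1-o(1)$ every reading of (1) has an equilibrium whose supports have size $k+1\le(\log n)^2$.*

*Proof.* The bounds on $A_{00}$ and $B_{00}$ hold with probability $1-o(1)$. For a regular candidate let $T=(A_{ij}-A_{0j})_{i\in I,\,j\in J}$. Condition on $Ay$, on row $0$ of $A$, and on $B$. This determines whether $\mathcal E(\gamma)$ occurs. The vectors $(A_{ij})_{j\in J}$, $i\in I$, remain independent and Gaussian, with covariance
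$$\mathrm{Id}-y_Jy_J^T/\|y\|^2\succeq\tfrac12\mathrm{Id}.$$
So $T$ is distributed as $2^{-1/2}G_k$ plus an independent matrix. Theorem 2 gives $\Pr(\|T^{-1}\|>L^2\mid\mathcal E(\gamma))=o(1)$, and the same holds for the column player's matrix $T'$.

The part of $X$ coming from candidates with $\max(\|T^{-1}\|,\|T'^{-1}\|)>L^2$ therefore has mean $o(1)$. By Proposition 1, with probability $1-o(1)$ some regular candidate satisfies $\mathcal E(\gamma)$ and has both norms at most $L^2$. Also, with probability $1-o(1)$, all payoffs are at most $3\sqrt L$ in absolute value.

Fix such a game and candidate. Let $(\hat A,\hat B)$ be a reading, and form $\hat T$ from $\hat A$. The entries have moved by at most $1/n$, so $\|\hat T^{-1}\|\le2L^2$ and $|(\hat Ay)_i-(\hat Ay)_0|\le3\tau$ for $i\in I$. Hence there is a vector $\delta$ supported on $J$, with
$$\|\delta\|\le6L^2\sqrt k\,\tau\le6L^{-4},$$
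such that $\hat A(y+\delta)$ is constant on $I\cup\{0\}$. Since $h\ge L^{-3/2}$, the weights of $y+\delta$ on $J$ are positive. The correction changes each payoff by at most $4\sqrt{Lk}\,\|\delta\|=o(1/L)$, so all other rows remain strictly worse. Correcting $x$ in the same way and normalizing gives a solution of (2). ∎

### 3.2 Small noise (every equilibrium is spread out)

Let $n=b^{100}$ for an integer $b$, and divide the rows and the columns into $b$ equal blocks. For a $b\times b$ matrix $P$, let $\hat P$ be the corresponding blockwise constant $n\times n$ matrix. Let $Z$ have independent uniform $\pm1$ entries, independent of $G,G'$, and set
$$\kappa=400\log L,\qquad\sigma_0^2=\frac1{8\kappa},\qquad N=Z+\sigma_0G,\qquad N'=-Z+\sigma_0G'.$$
We study the games
$$(N+b^{-2}\hat P,\ N'+b^{-2}\hat P'),\qquad P,P'\in[0,1]^{b\times b}, \tag{10}$$
which have noise level $\sigma_0$.

Put $\ell(s)=\log\cosh s$. The logarithmic moment generating functions of $N_{ij}$ and of $(N_{ij},N'_{ij})$ are
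$$\Lambda(s)=\tfrac12\sigma_0^2s^2+\ell(s),\qquad\Psi(\alpha,\beta)=\tfrac12\sigma_0^2(\alpha^2+\beta^2)+\ell(\alpha-\beta).$$
For $s\ge0$ define
$$H_0(s)=s\tanh s-\ell(s),\qquad H(s)=\tfrac12\sigma_0^2s^2+H_0(s),\qquad\Gamma(s)=\ell(\min(s,\kappa)).$$
When applied to a vector, each of $\Lambda,H_0,H,\Gamma$ denotes the sum over its coordinates.

Concavity of $\tanh$ gives $s\tanh s\le2\ell(s)$. Hence $\ell(s)/s^2$ is decreasing and $H_0\le\ell$. Also, $H_0$ increases from $0$ to $\log2$, and $\ell(\kappa)\ge\kappa/2$. We record that
$$H_0\le\Gamma,\qquad 0\le H'(s)\le2s,\qquad \ell(s)\ge\frac{s^2}{2\kappa}\ \text{ for }0\le s\le\kappa. \tag{11}$$

The *scale* $\lambda(y)$ of a probability vector $y$ is the unique $\lambda\in(1,\sqrt n)$ with
$$H(\lambda y)+2\log\lambda=0.98L.$$
It satisfies $\|\lambda y\|^2\le2L/\sigma_0^2\le L^2/4$. A large scale therefore means that $y$ is spread out.

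Let $\mathcal G$ be the set of integer powers of $1+L^{-4}$ in $[1/n,n]$, so that $|\mathcal G|\le L^6$. A *grid vector* is a nonzero vector with entries in $\mathcal G\cup\{0\}$. The next lemma is a form of the sampling argument of [2, 9].

**Lemma 3.** *Suppose $\max|N_{ij}|\le\sqrt L$, and let $y$ be a probability vector of scale $\lambda$. There is a grid vector $\eta$, supported in the support of $y$, with at most $2\lambda^2L^6$ nonzero entries, such that*
$$\|N(\eta-\lambda y)\|_\infty\le1,\qquad\|\eta\|\le L,\qquad\lambda/2\le\|\eta\|_1\le2\lambda,\qquad|H(\eta)-H(\lambda y)|\le1.$$

*Proof.* Let $g$ be the least element of $\mathcal G$ that is at least $1/(\lambda L^6)$. Round the coordinates of $\lambda y$, independently and without bias, to neighboring points of $\{0\}\cup(\mathcal G\cap[g,\infty))$. The errors $\delta_j$ satisfy $|\delta_j|\le L^{-3}$ and
$$\sum_jE\delta_j^2\le g\lambda+L^{-8}\|\lambda y\|^2\le3L^{-6}.$$
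Bernstein's inequality gives $\Pr(|(N\delta)_i|>1)\le2e^{-L^2}$ for each $i$. With probability $1-o(1)$ we also have $\|\delta\|\le L^{-2}$ and $|\sum_j\delta_j|\le1/2$. Together with (11), these imply the last three bounds. The expected support size is at most $\lambda/g\le\lambda^2L^6$, so the support bound holds with probability at least $1/2$. ∎

Let $\bar F_\zeta(u)=\Pr((N\zeta)_1>u)$. We need a lower bound on this tail that nearly matches the Chernoff bound.

**Lemma 4.** *Let $\zeta\ge0$ be a nonzero vector, $s=\sigma_0\|\zeta\|$ and $V=\sum_j\zeta_j^2/\cosh^2\zeta_j$. Then*
$$\log\bar F_\zeta\big(\Lambda(\zeta)+H(\zeta)\big)\ge-H(\zeta)-\frac V{2s^2}-\log\big(3(1+s+\sigma_0^{-1})\big).$$

*Proof.* Put $Y=\sum_j\zeta_j(Z_{1j}-\tanh\zeta_j)$. Since $\Lambda(\zeta)+H(\zeta)=s^2+\sum_j\zeta_j\tanh\zeta_j$, the tail probability equals $E\bar\Phi(s-Y/s)$. Tilt the law of each $Z_{1j}$ by $e^{\zeta_jZ_{1j}}$. The tilted law $Q$ has relative entropy $H_0(\zeta)$, and under $Q$ the variable $Y$ has mean $0$ and variance $V$. By Jensen's inequality,
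$$\log E\bar\Phi(s-Y/s)\ge-H_0(\zeta)+E_Q\log\bar\Phi(s-Y/s).$$
Now use (3), together with $E_Q(s-Y/s)^2=s^2+V/s^2$ and $E_Q|s-Y/s|\le s+\sigma_0^{-1}$. ∎

For $\xi,\eta>0$ and $r,r'\in[1,5/4]$, define
$$w=\min(\xi,\kappa),\quad w'=\min(\eta,\kappa),\quad\mu=\min(w,w'),\quad\alpha=\frac{r\eta w}\mu,\quad\beta=\frac{r'\xi w'}\mu. \tag{12}$$
The following inequality extracts the penalty from the zero-sum part.

**Lemma 5.** *With the notation (12),*
$$w\Lambda(r\eta)+w'\Lambda(r'\xi)-\mu\Psi(\alpha,\beta)\ge\tfrac14\big(w\Gamma(\eta)+w'\Gamma(\xi)\big).$$

*Proof.* By symmetry assume $w\ge w'$. Since $\ell(s)/s$ is increasing, it suffices to bound the left side below by $w'\ell(w)/2$.

If $w'=\kappa$, the left side equals $\kappa(\ell(\alpha)+\ell(\beta)-\ell(\alpha-\beta))$ with $\alpha,\beta\ge\kappa$. This is at least $\kappa\ell(\kappa)$.

If $w'<\kappa$, then $\mu=w'=\eta$, $\alpha=rw$ and $\beta=r'\xi\ge w$. After its first term is dropped, the left side equals
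$$w'\big(\ell(\beta)-\ell(\beta-\alpha)-\tfrac12\sigma_0^2\alpha^2\big).$$
When $\beta\ge\alpha$, convexity gives $\ell(\beta)-\ell(\beta-\alpha)\ge\ell(\alpha)\ge\ell(w)$. Otherwise $|\beta-\alpha|\le w/4$, and the difference is at least $\frac34\ell(w)$. Finally, $\frac12\sigma_0^2\alpha^2\le w^2/(8\kappa)\le\frac14\ell(w)$ by (11). ∎

Let $\mathcal R$ consist of $\lceil L^3\rceil+1$ equally spaced points from $1$ to $5/4$. A *labeling* of $(I,J)$ assigns a pair $(\xi_i,r_i)\in\mathcal G\times\mathcal R$ to each $i\in I$ and a pair $(\eta_j,r'_j)\in\mathcal G\times\mathcal R$ to each $j\in J$. Through (12) it defines $w_i,w'_j,\mu_{ij},\alpha_{ij},\beta_{ij}$, and we put
$$Y_{ij}=\alpha_{ij}N_{ij}+\beta_{ij}N'_{ij}-\Psi(\alpha_{ij},\beta_{ij}).$$
A *discount* is a blockwise constant vector $d$ of integers in $[0,L]$ with $\sum_ie^{d_i}\le4n$. Discounts will account for the advantage that $P$ or $P'$ gives to some blocks.

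**Proposition 2.** *With probability $1-o(1)$ the following statements hold, and (a) and (b) also hold for $N'^T$.*

*(a) We have $\max|N_{ij}|\le\sqrt L$. The average of any column of $N$ over any block is at most $3\sqrt{Lb/n}$ in absolute value. For all $I,J$,*
$$\Big|\sum_{I\times J}N_{ij}\Big|\le3\sqrt{L|I||J|(|I|+|J|)}.$$

*(b) For every grid vector $\eta$ with $s$ nonzero entries,*
$$n\bar F_\eta\big(\max_i(N\eta)_i\big)\le3sL,\qquad\sum_{\text{blocks }\mathcal B}\frac nb\,\bar F_\eta\big(\max_{i\in\mathcal B}(N\eta)_i\big)\le6sL+2b.$$

*(c) For all $I,J$, possibly empty, all labelings, and all discounts $d,d'$,*
$$\sum_{I\times J}Y_{ij}\le\sum_{i\in I}\Big(\log\frac{nL^{11}}{|I|}-d_i\Big)+\sum_{j\in J}\Big(\log\frac{nL^{11}}{|J|}-d'_j\Big)+bL\,\mathbf 1_{(d,d')\ne0}.$$

*Proof.* The first claim in (a) holds because $\sigma_0\to0$. The other two follow from union bounds, since the entries are independent and subgaussian with variance proxy $2$.

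For (b), fix $\eta$. The variables $\bar F_\eta((N\eta)_i)$ are independent and uniform on $[0,1]$. The first quantity, and each of the $b$ independent summands in the second, is therefore stochastically dominated by a standard exponential variable. The failure probability is at most $e^{-3sL}+2^be^{-3sL-b}\le2n^{-3s}$. There are at most $n^{2s}$ choices of $\eta$, and we sum over $s\ge1$.

For (c), the $Y_{ij}$ are independent and $Ee^{Y_{ij}}=1$. Each inequality thus fails with probability at most the exponential of minus its right side. There are at most $2L^9$ labels per index, and
$$\sum_{|I|=a}\ \prod_{i\in I}e^{d_i}\le\frac{(4n)^a}{a!}.$$
For fixed $d,d'$, the failure probabilities with $|I|=a$ and $|J|=a'$ therefore sum to at most $(8e/L^2)^{a+a'}$, with an extra factor $e^{-bL}$ if $(d,d')\ne0$. There are at most $e^{bL}$ pairs of discounts. Summing over $a+a'\ge1$ gives $o(1)$. ∎

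Part (c) bounds the payoffs inside a cell from above. The next proposition bounds them from below when the cell contains an equilibrium.

**Proposition 3.** *Suppose the conclusions of Proposition 2 hold. Let $(x,y)$ be an equilibrium of a reading of (10), let $\lambda=\lambda(y)$, and let $\eta$ be given by Lemma 3. There are a discount $d$, equal to zero if $\lambda\le b^2$, and numbers $r_i\in\mathcal R$ such that, whenever $x_i>0$,*
$$r_i(N\eta)_i\ge\Lambda(r_i\eta)+L-2\log\lambda-d_i-\mathrm{err}(y). \tag{13}$$
*If $\lambda>n^{1/4}$, then $\mathrm{err}(y)=b$. If $\lambda\le n^{1/4}$, then $\mathrm{err}(y)=\Gamma(\eta)/20+10\log L$, and moreover $\Gamma(\eta)\ge\kappa/2$.*

*Proof.* Suppose first that $\lambda>n^{1/4}$. A row with $x_i>0$ earns at least the average payoff of its block, and $\hat Py$ is constant on that block. By (a) and Lemma 3, $(N\eta)_i\ge-3\sqrt{Lb}-2$. Since $\Lambda(\eta)\le\|\eta\|^2\le L^2$, (13) holds with $r_i=1$ and $d=0$.

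Now suppose $\lambda\le n^{1/4}$. Then $\|\eta\|^2\ge H(\eta)\ge0.48L-1\ge\kappa^2$, so (11) gives $\Gamma(\eta)\ge\kappa/2$.

Let $\theta_i$ be the maximum of $N\eta$ over all rows if $\lambda\le b^2$, and over the block of $i$ otherwise. In either case $\lambda b^{-2}\hat Py$ varies by at most $1$ over the rows being compared. The equilibrium conditions and Lemma 3 therefore give
$$(N\eta)_i\ge\theta_i-4\qquad\text{whenever }x_i>0. \tag{14}$$

Put $m=\lambda^2L^8$. By (b), $\sum_i\bar F_\eta(\theta_i)\le m$. Let $d_i$ be the least nonnegative integer with $\bar F_\eta(\theta_i)\le e^{d_i}m/n$. Then $d$ is blockwise constant, $d_i\le\log b+1$ and $\sum_ie^{d_i}\le n+en$. Thus $d$ is a discount, and it vanishes if $\lambda\le b^2$.

Apply Lemma 4 to $\zeta=r\eta$ with $r\in\mathcal R$. Here $0.4\sigma_0^2L\le s^2\le4L$ and $V\le\min(\|\zeta\|^2,C\Gamma(\eta))$. Hence
$$\bar F_{r\eta}\big(\Lambda(r\eta)+H(r\eta)\big)\ge e^{-H(r\eta)-\rho},\qquad\rho=\log L+\min(4\kappa,\Gamma(\eta)/20). \tag{15}$$
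Let $r_i$ be the largest $r\in\mathcal R$ with
$$H(r\eta)+\rho\le\log(n/m)-d_i.$$
The value $r=1$ qualifies, because $H(\eta)\le0.98L-2\log\lambda+1$ and $d_i\le0.01L+1$. For $r=r_i$, the right side of (15) is at least $e^{d_i}m/n\ge\bar F_{r_i\eta}(r_i\theta_i)$. The tail function is strictly decreasing, so
$$r_i\theta_i\ge\Lambda(r_i\eta)+H(r_i\eta). \tag{16}$$

It remains to bound $H(r_i\eta)$ from below. By (11), one step in $\mathcal R$ changes $H(r\eta)$ by at most $1$. If $r_i<5/4$, maximality therefore gives
$$H(r_i\eta)\ge L-2\log\lambda-d_i-9\log L-\Gamma(\eta)/20-1. \tag{17}$$
If $r_i=5/4$, then $H(5\eta/4)\le L-2\log\lambda\le H(\eta)+0.02L+1$. Since $H_0$ is increasing, this forces $\frac12\sigma_0^2\|\eta\|^2\le0.04L$, and so $\Gamma(\eta)\ge H_0(\eta)\ge0.4L$. Then (17) follows from $H(r_i\eta)\ge H(\eta)\ge0.98L-2\log\lambda-1$.

Combining (14), (16) and (17) proves (13). ∎

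We can now compare the two bounds.

**Theorem 4.** *With probability $1-o(1)$, every equilibrium $(x,y)$ of every reading of every game (10) satisfies $\|x\|,\|y\|\le Ln^{-1/5}$.*

*Proof.* Assume the conclusions of Proposition 2. It suffices to show that both scales exceed $n^{1/5}$. Suppose not. By symmetry we may assume $\lambda(x)\le\lambda(y)$ and $\lambda(x)\le n^{1/5}$.

Apply Proposition 3 to both players. This gives grid vectors $\xi,\eta$, a labeling of their supports, and discounts $d,d'$. All sums below run over these supports. Put $W=\sum_iw_i$ and $W'=\sum_jw'_j$. Since $\xi_i/L\le w_i\le\xi_i$, and likewise for $\eta$,
$$\frac{\lambda(x)}{2L}\le W\le2\lambda(x),\qquad\frac{\lambda(y)}{2L}\le W'\le2\lambda(y). \tag{18}$$

We estimate
$$\Sigma=\sum_{i,j}\mu_{ij}Y_{ij}+\sum_iw_id_i+\sum_jw'_jd'_j$$
in two ways. By (12),
$$\sum_{i,j}\mu_{ij}Y_{ij}=\sum_iw_ir_i(N\eta)_i+\sum_jw'_jr'_j(N'^T\xi)_j-\sum_{i,j}\mu_{ij}\Psi(\alpha_{ij},\beta_{ij}).$$
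So (13) and Lemma 5 give
$$\Sigma\ge W\Big(L-2\log\lambda(y)+\tfrac14\Gamma(\eta)-\mathrm{err}(y)\Big)+W'\Big(L-2\log\lambda(x)+\tfrac14\Gamma(\xi)-\mathrm{err}(x)\Big). \tag{19}$$

For the upper bound, apply (c) to $I_s=\{i:w_i>s\}$ and $J_s=\{j:w'_j>s\}$, and integrate over $0<s<\kappa$. The left side integrates to $\sum\mu_{ij}Y_{ij}$. On the right side, use $-u\log u\le q-u\log q$ with $u=|I_s|$ and $q=c^2e^{-cs}$, where $c=\lambda(x)/L^4$. This gives
$$-\int_0^\kappa|I_s|\log|I_s|\,ds\le c-2W\log c+\frac c2\sum_iw_i^2\le W\big(9\log L-2\log\lambda(x)\big),$$
where the last step uses $\|\xi\|\le L$ and (18). The analogous bound holds for $J_s$. If $(d,d')\ne0$, then $\lambda(y)>b^2$, so $\kappa bL\le W'$ by (18). Altogether,
$$\Sigma\le W(L-2\log\lambda(x))+W'(L-2\log\lambda(y))+21(W+W')\log L. \tag{20}$$

When (19) and (20) are compared, the terms $WL$ and $W'L$ cancel. The scales leave the term $2(W-W')\log(\lambda(y)/\lambda(x))$. This can be positive only if $W>W'$, and then (18) gives $\lambda(y)/\lambda(x)\le4L$. It is therefore at most $3W\log L$, and
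$$W\Big(\tfrac14\Gamma(\eta)-\mathrm{err}(y)-24\log L\Big)+W'\Big(\tfrac14\Gamma(\xi)-\mathrm{err}(x)-24\log L\Big)\le0. \tag{21}$$

The coefficient of $W'$ is at least $\kappa/10-34\log L=6\log L$. If $\lambda(y)\le n^{1/4}$, the same is true of the coefficient of $W$. If $\lambda(y)>n^{1/4}$, the first term is at least $-2bW\ge-4n^{0.21}$, while $W'\ge n^{1/4}/(2L)$. In both cases the left side of (21) is positive, a contradiction. ∎

## 4 Equilibrium computation

We now translate the two theorems of §3 into statements about $\mathrm{SN}(\sigma)$.

**Theorem 5.** *Under Assumption 1, a deterministic algorithm solves $\mathrm{SN}(\sigma)$ in time $n^{O(\log^2n)}$, with success probability $1-o(1)$.*

*Proof.* Solve the linear feasibility problem (2) for every pair $(I,J)$ with $|I|=|J|\le L^2$. There are $n^{O(L^2)}$ pairs, and each takes polynomial time. By Theorem 3, one of them is feasible with probability $1-o(1)$. ∎

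For the lower bound we decode by summing over blocks, as in [4].

**Theorem 6.** *Under Assumption 2, $\mathrm{SN}(\sigma)$ is PPAD-hard under randomized polynomial-time reductions.*

*Proof.* Let $(P,P')$ be an instance of the problem in Theorem 1, and put $n=b^{100}$. Assumption 2 gives $\sigma\le\sigma_0/2$. The means
$$\bar A=\frac\sigma{\sigma_0}(Z+b^{-2}\hat P),\qquad\bar B=\frac\sigma{\sigma_0}(-Z+b^{-2}\hat P')$$
therefore have entries in $[-1,1]$, and the game (1) is a positive multiple of (10). The corresponding input can be sampled in polynomial time, up to total variation distance $o(1)$.

With probability at least $1/2-o(1)$, an algorithm for $\mathrm{SN}(\sigma)$ returns an equilibrium $(x,y)$ of a reading of (10), and the conclusions of Proposition 2 and Theorem 4 hold. Write $x$ and $y$ as integrals of the indicator vectors of their level sets. Since $|\{i:x_i>s\}|\le1/s$, and likewise for $y$, Proposition 2(a) gives
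$$|x^TNy|\le6\sqrt L\big(\|x\|_\infty^{1/2}+\|y\|_\infty^{1/2}\big)\le12Lb^{-10}.$$

Let $\bar x,\bar y\in\mathbb R^b$ be the vectors of block sums of $x,y$. The row player cannot gain by switching to the uniform distribution on a block. Hence
$$b^{-2}\Big(\max_l(P\bar y)_l-\bar x^TP\bar y\Big)\le12Lb^{-10}+3\sqrt{Lb/n}+2/n\le b^{-3}.$$
The same estimate holds for the column player. So $(\bar x,\bar y)$ solves the given instance. A proposed solution can be checked in polynomial time, so the success probability can be amplified by repetition. ∎

## 5 Examples

Our constants are not optimized, and the estimates take effect only for extremely large $n$. The two examples below are therefore analytic.

**Example 1.** The means can still shape the game under Assumption 1. Let $n$ be even and $\bar A_{ij}=-\bar B_{ij}=(-1)^{i+j}$. Let $\pi$ be the probability that the largest entry in a column of $A$ occurs at a position with mean $-1$. Then $\pi=\Pr(M'-M>2/\sigma)$, where $M,M'$ are independent maxima of $n/2$ standard normal variables. Since $\sqrt L(M'-M)$ is tight, $\pi\to0$ whenever $\sigma=o(\sqrt L)$.

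Each position is a pure equilibrium with probability $4\pi(1-\pi)/n^2$. The expected number of pure equilibria thus tends to $0$, whereas it equals $1$ for zero means. Theorem 3 nevertheless applies from $\sigma=\sqrt{\log L}$ onward.

**Example 2.** The transition occurs within a single family of games. Let $n=b^{100}$ and $\bar A=-\bar B=Z/2$. At $\sigma=\sigma_0/2$, apply Theorem 4 with $P=P'=0$. A probability vector $x$ has at least $\|x\|^{-2}$ nonzero entries, so with high probability every equilibrium uses at least $n^{2/5}/(\log n)^2$ strategies of each player. After $\sigma$ is multiplied by $114\log\log n$, Theorem 3 gives with high probability an equilibrium that uses at most $(\log n)^2$.

## References

1. Achlioptas, D., Peres, Y.: The threshold for random $k$-SAT is $2^k\log2-O(k)$. J. Amer. Math. Soc. 17 (2004)
2. Althöfer, I.: On sparse approximations to randomized strategies and convex combinations. Linear Algebra Appl. 199 (1994)
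3. Bárány, I., Vempala, S., Vetta, A.: Nash equilibria in random games. Random Structures Algorithms 31, 391–405 (2007)
4. Boodaghians, S., Brakensiek, J., Hopkins, S.B., Rubinstein, A.: Smoothed complexity of 2-player Nash equilibria. FOCS (2020). arXiv:2007.10857
5. Chen, X., Deng, X., Teng, S.-H.: Settling the complexity of computing two-player Nash equilibria. J. ACM 56 (2009)
6. Collevecchio, A., Lugosi, G., Vetta, A., Zhang, R.-R.: Finding a Nash equilibrium of a random win-lose game in expected polynomial time. arXiv:2510.12846 (2025)
7. Daskalakis, C., Goldberg, P.W., Papadimitriou, C.H.: The complexity of computing a Nash equilibrium. SIAM J. Comput. 39 (2009)
8. Lamm, M., Lu, S., Budhiraja, A.: Individual confidence intervals for true solutions to stochastic variational inequalities. arXiv:1406.6972 (2014)
9. Lipton, R.J., Markakis, E., Mehta, A.: Playing large games using simple strategies. ACM Conference on Electronic Commerce (2003)
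10. McKelvey, R.D., Palfrey, T.R.: Quantal response equilibria for normal form games. Games Econom. Behav. 10 (1995)
11. Robinson, S.M.: Normal maps induced by linear transformations. Math. Oper. Res. 17 (1992)
12. Sankar, A., Spielman, D.A., Teng, S.-H.: Smoothed analysis of the condition numbers and growth factors of matrices. SIAM J. Matrix Anal. Appl. 28 (2006)
13. Spielman, D.A., Teng, S.-H.: Smoothed analysis of algorithms and heuristics: progress and open questions. In: Foundations of Computational Mathematics, Santander 2005. Cambridge University Press (2006)
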